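\documentclass{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm, esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\MA}{\mathrm{MA}_s}
\newcommand{\K}{\mathcal K}
\newcommand{\dist}{\operatorname{dist}}

\title{Optimal regularity for a nonlocal Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The entire solution of the nonlocal Monge-Amp\`ere problem of Caffarelli and Silvestre, of order $s\in(1,2)$, was known to be $C^{1,1}$. We prove that it has a positive definite Hessian and is locally $C^{2+2s}$. We also show that this exponent is optimal, even for smooth and strictly convex data.
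\end{abstract}

\section{Introduction}

Strictly convex solutions of the classical Monge-Amp\`ere equation
\[ \det D^2u=f \]
are smooth when $f$ is smooth and positive. One reason is that the equation turns an upper bound for $D^2u$ into a lower bound. A $C^{1,1}$ solution therefore solves a uniformly elliptic equation, to which the theorems of Evans, Krylov and Schauder apply.

Caffarelli and Silvestre \cite{CS} introduced an analog of order $s\in(1,2)$,
\[ \MA u(x)=\inf_K\int_{\R^d}\big(u(x+y)-u(x)-y\cdot\grad u(x)\big)K(y)\dd y, \]
where $K$ ranges over the rearrangements of $|y|^{-d-s}$. They studied the problem
\begin{equation}\label{e:problem}
\MA u=u-\varphi\quad\text{in }\R^d,\qquad u-\varphi\to0\quad\text{at infinity}.
\end{equation}
Their datum $\varphi$ is smooth and strictly convex, and $\varphi(Rx)/R$ converges as $R\to\infty$ to a cone which is smooth away from the origin. They proved that there is a unique solution and that $\|D^2u\|_\infty\le\|D^2\varphi\|_\infty$. They asked whether $u$ is better than $C^{1,1}$ \cite[Section 6.5]{CS}. Caffarelli and Soria-Carro \cite{CSC} later reached the same $C^{1,1}$ regularity for a family of related operators. We know of no result beyond $C^{1,1}$.

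In this paper we determine the optimal regularity of $u$. We assume only that
\begin{equation}\label{e:H}
\varphi\text{ is convex, }\grad\varphi\text{ and }D^2\varphi\text{ are bounded, and the graph of }\varphi\text{ contains no line.}
\end{equation}
This covers the data of \cite{CS}, where the bound on $D^2\varphi$ is also used. Theorem \ref{t:main} says that $u$ is always $C^3$, that $D^2u>0$ everywhere, and that
\[ \varphi\in C^{\gamma}_{loc}\ \Longrightarrow\ u\in C^{\gamma+s}_{loc}\qquad\text{for noninteger }\gamma\in(1,2+s]. \]
When $\gamma+s$ is an integer, the conclusion refers to the Zygmund class. In particular, a smooth datum gives $u\in C^{2+2s}_{loc}$. One would expect $u$ to be $C^\infty$ in that case, but this is false. For every $d\ge1$ and $s\in(1,2)$, Theorem \ref{t:example} gives a smooth, strictly convex datum, with $\varphi(Rx)/R\to2|x|$ and with bounded derivatives of every positive order, whose solution is not $C^{2+2s+\eps}$ near the origin for any $\eps>0$.

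The classical argument does not carry over. The tail of the integral can keep $\MA u$ positive where $D^2u$ degenerates, so a bound for $D^2u$ gives no ellipticity. The situation is different for the operator of Caffarelli and Charro \cite{CC}, which uses only linear changes of variables and does become uniformly elliptic; see also \cite{CGS}. Moreover, the nonlocal Evans-Krylov theorems \cite{CS2,Serra} only give $C^{s+\alpha}$ for a small $\alpha$. Our main tool is a second concavity property of $\MA$, which appears after a Legendre transform. It gives a lower bound for $D^2u$, and together with the usual concavity it gives the H\"older continuity of $D^2u$. The obstruction to smoothness comes from the tail, which is a $C^{2+s}$ function of $\grad u$ and in general no better.

Several ideas are borrowed. The use of convexity in the dual variables goes back to Alvarez, Lasry and Lions \cite{ALL}, and our lower bound for $D^2u$ is modeled on Pogorelov's estimate. The transport argument in Lemma \ref{l:small} follows Cordero-Erausquelin, Nazaret and Villani \cite{CNV}. The functions $w_m$ below are a variant of the Ulam floating bodies and functions of \cite{HSW,LWYZ}, and \eqref{e:dupin} is a form of Dupin's formula. Section \ref{s:holder} follows the scheme of Evans and Krylov, with a bump function argument as in \cite{Sil,CS2}.

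Section \ref{s:definitions} fixes the notation, and section \ref{s:legendre} rewrites the operator in terms of the Legendre transform. In section \ref{s:problem} we solve \eqref{e:problem} under the assumption \eqref{e:H} and bound $D^2u$ from below. In section \ref{s:holder} we show that $u$ is $C^{2,\alpha}$. Section \ref{s:tail} studies the tail, and section \ref{s:optimal} contains the two theorems. Section \ref{s:questions} collects some remarks and open questions.

\section{Definitions}\label{s:definitions}

Throughout, $d\ge1$ and $s\in(1,2)$. We write
\[ \delta_ev(x)=v(x+e)+v(x-e)-2v(x), \]
and $a\approx b$ means that $a/b$ lies between two positive constants. The H\"older-Zygmund space $C^\gamma_*$ is the usual H\"older space $C^\gamma$ when $\gamma$ is not an integer. We denote by $\K_\Lambda$ the class of convex functions $v$ on $\R^d$ with $|\grad v|\le\Lambda$ and $D^2v\le\Lambda I$.

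\subsection{The operator}

We use the pointwise definition of \cite{CS}.

\begin{defn}
A kernel $K\ge0$ is admissible if $|\{K>r^{-d-s}\}|=|B_r|$ for all $r>0$. For a continuous function $v$ we set
\[ \MA v(x)=\sup_{b\in\partial v(x)}\ \inf_{K\text{ admissible}}\int_{\R^d}\big(v(x+y)-v(x)-b\cdot y\big)K(y)\dd y, \]
which is $-\infty$ if $v$ has no supporting plane at $x$.
\end{defn}

Let
\[ \kappa(m)=\Big(\frac m{|B_1|}\Big)^{-1-s/d},\qquad F(m)=\int_m^\infty\kappa=c\,m^{-s/d},\qquad \dd\nu=mF''(m)\dd m=c'm^{-1-s/d}\dd m. \]
Given $v\in\K_\Lambda$ and a point $x$, put $\tilde v(y)=v(x+y)-v(x)-y\cdot\grad v(x)$, and let $\mu(t)$ be the volume of the section $\{\tilde v<t\}$. Then
\begin{equation}\label{e:formula}
\MA v(x)=\int_0^\infty F(\mu(t))\dd t .
\end{equation}
Indeed, $\int\tilde vK=\int_0^\infty\int_{\{\tilde v\ge t\}}K\dd y\dd t$. The inner integral is at least $F(\mu(t))$, with equality for all $t$ when $K$ is arranged in the order opposite to $\tilde v$. If one section is unbounded, then all have infinite volume and both sides of \eqref{e:formula} vanish. See \cite[Lemma 3.5 and Proposition 3.8]{CS}.

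Since $\tilde v(y)\le C\min(|y|^2,|y|)$, we have
\begin{equation}\label{e:volume}
\mu(t)\ge c\max(t^{d/2},t^d),\qquad F(\mu(t))\le C\min(t^{-s/2},t^{-s}).
\end{equation}
The last function is integrable on $(0,\infty)$.

\subsection{The set of slopes}

For $v\in\K_\Lambda$, the limit $\Phi(y)=\lim_{R\to\infty}v(Ry)/R$ is the support function of a compact convex set. We call its interior $P$. Suppose that the graph of $v$ contains no line. Then $\Phi(y)+\Phi(-y)>0$ for $y\neq0$, so $P\neq\emptyset$. The gradient of $v$ takes values in $\overline P$, and the Legendre transform $v^*$ is finite and locally Lipschitz in $P$. For $p$ in a compact subset of $P$,
\begin{equation}\label{e:coercive}
c|y|-C\le v(y)-p\cdot y+v^*(p)\le C|y|+C .
\end{equation}
Let $p\in\overline P$, and let $\theta$ be an outer unit normal at a point of $\partial P$ nearest to $p$. Since $v(y+z)\le v(y)+\Phi(z)$,
\begin{equation}\label{e:ray}
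v(y+\tau\theta)-v(y)-\tau p\cdot\theta\le\tau\dist(p,\partial P)\qquad\text{for all }y\in\R^d,\ \tau\ge0 .
\end{equation}

\begin{lemma}\label{l:basic}
The operator $\MA$ is uniformly bounded on $\K_\Lambda$. If $v_n\to v$ locally uniformly in $\K_\Lambda$, then $\MA v_n\to\MA v$ pointwise. If the graph of $v\in\K_\Lambda$ contains no line, then $\MA v(x)>0$ exactly when $\grad v(x)\in P$, and $\MA v\to0$ at infinity.
\end{lemma}

\begin{proof}
The bound follows from \eqref{e:formula} and \eqref{e:volume}. If $v_n\to v$, then $\grad v_n\to\grad v$, and by convexity $\mu_n(t)\to\mu(t)\in(0,\infty]$ for each $t>0$. We conclude by dominated convergence.

The sections at $x$ are bounded if $\grad v(x)\in P$, by \eqref{e:coercive}, and unbounded otherwise, by \eqref{e:ray}. As $|x|\to\infty$, \eqref{e:coercive} forces $\dist(\grad v(x),\partial P)\to0$. The section of height $t$ contains a ball of radius $c\sqrt t$ and a segment of length $t/\dist(\grad v(x),\partial P)$. So its volume tends to infinity, and we use dominated convergence again.
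\end{proof}

\section{Evaluating the operator with the Legendre transform}\label{s:legendre}

In this section $u\in\K_\Lambda$, its graph contains no line, and $w=u^*$. For $p\in P$ we define
\begin{gather*}
\tilde u_p(y)=u(y)-p\cdot y+w(p)\ge0,\qquad S(p,t)=\{\tilde u_p<t\},\\
V(p,t)=|S(p,t)|,\qquad G(p)=\int_0^\infty F(V(p,t))\dd t .
\end{gather*}
The zero set of $\tilde u_p$ is $\partial w(p)=\{\grad u=p\}$, and $\MA u=G(p)$ on this set. By convexity,
\begin{equation}\label{e:doubling}
V(p,\lambda t)\le\lambda^dV(p,t)\qquad\text{for }\lambda\ge1 .
\end{equation}
Thus $V$ is continuous, and $V(p,\cdot)$ increases from $|\partial w(p)|$ to $\infty$.

For $m>0$ we introduce the convex function
\[ w_m(p)=\max_{|A|=m}\fint_A\big(p\cdot y-u(y)\big)\dd y\ \le\ w(p). \]
If $m>|\partial w(p)|$, the maximum is attained at the section of slope $p$ and volume $m$. Otherwise it is attained at a subset of $\partial w(p)$, and $w_m(p)=w(p)$. In both cases $m(w-w_m)(p)=\int_0^\infty(m-V(p,t))_+\dd t$. Since $\int(m-V)_+F''(m)\dd m=F(V)$, we obtain
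\begin{equation}\label{e:dual}
G(p)=\int_0^\infty\big(w(p)-w_m(p)\big)\dd\nu(m).
\end{equation}

We need two bounds for the second differences of $w_m$. The first will be used for large sections and the second for small ones.

\begin{lemma}[Large sections]\label{l:large}
Let $Q\subset P$ be compact. There are $C,e_0>0$ such that for $p\in Q$, $|e|\le e_0$ and $m>0$,
\[ \delta_ew_m(p)\le C|e|(1+m^{1/d}). \]
If $m=V(p,t)$, then also $\delta_ew_m(p)\le C|e|^2(m^{1/d}+1/t)$.
\end{lemma}

\begin{proof}
By \eqref{e:volume} and \eqref{e:coercive}, the optimal sets for the slopes $p$ and $p\pm e$ lie in $B_\rho$, where $\rho=C(1+m^{1/d})$. Hence $\delta_ew_m(p)\le2|e|\rho$.

Let $m=V(p,t)$. Then $ct\le m^{1/d}\le C(1+t)$, so it suffices to prove $\delta_ew_m(p)\le C|e|^2\rho^2/t$. This follows from the first bound if $|e|\rho>t/2$. Otherwise, let $S=S(p,t)$ and let $A$ be optimal for $p+e$. Since $|A|=|S|$,
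\begin{align*}
m\Big(w_m(p+e)-w_m(p)-\fint_Se\cdot y\dd y\Big)&=\int(1_A-1_S)(e\cdot y+t-\tilde u_p)\dd y\\
&\le\int\big(|e|\rho-|t-\tilde u_p|\big)_+\dd y .
\end{align*}
By \eqref{e:doubling}, the set $\{|t-\tilde u_p|<|e|\rho\}$ has volume at most $Cm|e|\rho/t$. We finish by adding the same inequality for $-e$.
\end{proof}

\begin{lemma}[Small sections]\label{l:small}
Let $S=S(p,t)$ and $m=|S|$. Then $|\grad u-p|^2\le2\Lambda t$ in $S$, and
\[ \fint_S\grad u\dd y=p,\qquad\fint_Sw(\grad u)\dd y\le w(p)+td. \]
Moreover, if $p\pm e\in P$, then
\begin{equation}\label{e:BM}
\delta_ew_m(p)\le\fint_S(\delta_ew)(\grad u(y))\dd y .
\end{equation}
\end{lemma}

\begin{proof}
The first bound holds because $\tilde u_p\ge0$ and $D^2\tilde u_p\le\Lambda I$. Let $g=(t-\tilde u_p)_+$. The mean of $\grad u$ is $p$ because $\int\grad g=0$. Next, $w(\grad u)=w(p)+y\cdot\grad\tilde u_p-\tilde u_p$, and $\int_Sy\cdot\grad\tilde u_p=d\int g\le mtd$. This gives the bound for the mean of $w(\grad u)$.

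Let $A$ be optimal for $p+e$. By the theorems of Brenier \cite{Br} and McCann \cite{Mc}, there is a Lipschitz convex function $\phi$ such that $T=\grad\phi$ carries the Lebesgue measure on $S$ to that on $A$, and $\det D^2\phi=1$ almost everywhere in $S$. By the arithmetic-geometric mean inequality, $\Delta\phi\ge d$ in $S$ in the sense of measures. The definition of $w$ gives
\begin{align*}
(p+e)\cdot T-u(T)&\le w(\grad u+e)-(\grad u-p)\cdot T,\\
p\cdot y-u(y)&=w(\grad u)-(\grad u-p)\cdot y .
\end{align*}
We subtract and average over $S$. Since
\[ \int_S(\grad u-p)\cdot(T-y)\dd y=-\int\grad g\cdot(T-y)\dd y=\int g\,(\Delta\phi-d)\ge0, \]
we get $w_m(p+e)-w_m(p)\le\fint_S\big(w(\grad u+e)-w(\grad u)\big)\dd y$. Adding the same inequality for $-e$ gives \eqref{e:BM}.
\end{proof}

\section{The global problem}\label{s:problem}

From now on $\varphi$ satisfies \eqref{e:H}. We first extend the existence theorem of \cite{CS} to this class.

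\begin{prop}\label{p:existence}
Problem \eqref{e:problem} has a unique continuous solution $u$. It belongs to $\K_\Lambda$ for some $\Lambda$, and $u\ge\varphi$.
\end{prop}

\begin{proof}
Suppose that $u_1,u_2$ are solutions and $u_1-u_2$ has a positive maximum at $x$. The definition gives $\MA u_1(x)\le\MA u_2(x)$, so $u_1(x)\le u_2(x)$, which is absurd. This proves uniqueness.

Write $\langle x\rangle=\sqrt{1+|x|^2}$. We use \cite[Theorem 5.9 and Lemma 5.5]{CS} in the following special case. If the datum $\psi$ is smooth, strictly convex, and equal to $a\langle x\rangle-b$ outside a ball, then there is a convex solution, and its Hessian is bounded by $\|D^2\psi\|_\infty$.

Let $\sigma$ be smooth and convex, with $\sigma(t)=|t|$ for $|t|\ge1$. Let $f_n$ be a mollification of $\varphi$ at scale $1/n$, let $g_n=(\|\grad\varphi\|_\infty+1)\langle x\rangle-n$, and put
\[ \varphi_n=\tfrac12\big(f_n+g_n+\sigma(f_n-g_n)\big)+\tfrac1n\langle x\rangle . \]
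These data are of the special form above. They lie in a fixed class $\K_\Lambda$ and converge locally uniformly to $\varphi$. The corresponding solutions $u_n$ are convex and $u_n-\varphi_n$ is bounded, so $|\grad u_n|\le\Lambda$ and $u_n\in\K_\Lambda$. By Lemma \ref{l:basic}, $0\le u_n-\varphi_n\le C$, and a subsequence converges to a function $u\in\K_\Lambda$ with $\MA u=u-\varphi$. Since $u-\varphi$ is bounded, $u$ and $\varphi$ have the same set $P$. The same lemma then gives $u-\varphi\to0$ at infinity.
\end{proof}

In the rest of the paper $u$ is this solution, and we use the notation of section \ref{s:legendre}. The equation says that
\begin{equation}\label{e:dualeq}
G(p)+w(p)=p\cdot x-\varphi(x)\qquad\text{for all }p\in P,\ x\in\partial w(p).
\end{equation}
Let $x\in\partial w(p)$, $x_\pm\in\partial w(p\pm e)$ and $H(y)=\varphi(y)-p\cdot y$. Taking a second difference,
\begin{equation}\label{e:second}
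\delta_eG(p)+\delta_ew(p)=2H(x)-H(x_+)-H(x_-)+e\cdot(x_+-x_-).
\end{equation}

\begin{lemma}[Flat pieces]\label{l:flat}
We have $\grad u(x)\in P$ for every $x$, and $|\partial w(p)|=0$ for every $p\in P$.
\end{lemma}

\begin{proof}
Suppose that one of the statements fails. Subtracting the same affine function from $u$ and $\varphi$, we may assume that the offending slope is $0$ and that $\min u=0$. Let $Z=\{u=0\}$. Either (i) $0\in\partial P$, or (ii) $0\in P$ and $Z$ has interior points. Take $x_0\in Z$, an interior point in case (ii), and let $g_0=\MA u(x_0)$.

In case (i), $g_0=0$, so $u-\varphi$ has a minimum at $x_0$. In case (ii), $u-\varphi$ is constant on $Z$. In both cases $\grad\varphi(x_0)=0$, and hence $\varphi\ge\varphi(x_0)=-g_0$.

Let $q\in P$, $0<\tau<1$ and $x_\tau\in\partial w(\tau q)$. The function $f(\tau)=w(\tau q)$ is convex, $f(0)=0$, and $f(\tau)\ge\tau q\cdot x_0$. So $f'(0+)$ is finite. Since $q\cdot x_\tau\in\partial f(\tau)$, we get $u(x_\tau)=\tau q\cdot x_\tau-f(\tau)=o(\tau)$. Therefore
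\begin{equation}\label{e:littleo}
G(\tau q)=u(x_\tau)-\varphi(x_\tau)\le g_0+o(\tau).
\end{equation}

Consider case (i). Since $u\ge0$, we have $\tilde u_{\tau q}(y)\ge\tau\big(u(y)-q\cdot(y-x_0)\big)$. By \eqref{e:coercive}, $V(\tau q,\tau)\le C$. Hence $G(\tau q)\ge c\tau$, which contradicts \eqref{e:littleo}.

Consider case (ii), and take $q\ne0$ with $\pm q\in P$. By \eqref{e:littleo}, $\delta_{\tau q}G(0)\le o(\tau)$. For $m\le|Z|$, the nonnegative function $w-w_m$ vanishes at $0$, so its second difference there is nonnegative. For $m>|Z|$, Lemma \ref{l:large} shows that $\tau^{-1}\delta_{\tau q}w_m(0)$ tends to zero. It is dominated by $C(1+m^{1/d})$, which is $\nu$-integrable on $(|Z|,\infty)$ because $s>1$. Finally $\delta_{\tau q}w(0)\ge c\tau$, because $Z=\partial w(0)$ has interior points. Thus \eqref{e:dual} gives $\delta_{\tau q}G(0)\ge c\tau-o(\tau)$, a contradiction.
\end{proof}

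It follows that $u>\varphi$. By Dini's theorem, it also follows that $V(p,t)\to0$ as $t\to0$, locally uniformly in $p\in P$.

The next lemma provides the cutoff function for a Pogorelov estimate.

\begin{lemma}[The cutoff]\label{l:cutoff}
The function $\zeta=\varphi^*-w$ is positive in $P$ and tends to zero at $\partial P$.
\end{lemma}

\begin{proof}
By \eqref{e:dualeq}, $\zeta\ge G>0$. Let $z\in\partial\varphi^*(p)$ and $\tau>0$, and let $\theta$ be as in \eqref{e:ray}. One of the points $y=z$, $y=z+\tau\theta$ satisfies $|y|\ge\tau/2$. For this point,
\[ \zeta(p)\le\big(\varphi(y)-p\cdot y+\varphi^*(p)\big)+(u-\varphi)(y)\le\tau\dist(p,\partial P)+\sup_{\R^d\setminus B_{\tau/2}}(u-\varphi). \]
We let $p$ approach $\partial P$, and then let $\tau\to\infty$.
\end{proof}

\begin{prop}[Lower bound for the Hessian]\label{p:pogorelov}
The function $w$ is locally $C^{1,1}$ in $P$. Consequently, $\grad u$ is a locally bi-Lipschitz homeomorphism from $\R^d$ onto $P$, and $D^2u\ge cI$ on each compact set.
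\end{prop}

\begin{proof}
Fix a small $\eps>0$, and let $\eta=\zeta-\eps$ and $\Omega=\{\eta>0\}\Subset P$. Choose $e_0$ so that Lemma \ref{l:large} applies on $\overline\Omega$ and $4e_0<\dist(\Omega,\partial P)$. Let $k=4/(2-s)$. For $0<h<e_0$, set
\[ M=\max\Big\{\eta(p)^k\,\frac{\delta_ew(p)}{|e|^2}\ :\ p\in\overline\Omega,\ h\le|e|\le2e_0\Big\}. \]
It suffices to bound $M$ independently of $h$. The constants below may depend on $\eps$, but not on $h$.

Suppose that $M$ is large, and let $(p,e)$ attain the maximum. Then $p\in\Omega$, $|e|\le e_0$, and
\[ \Psi:=|e|^{-2}\delta_ew(p)=M\eta(p)^{-k}\ge cM. \]
Let $C_1$ be the constant of Lemma \ref{l:large}. Put $t_0=4C_1/\Psi$, $m_0=V(p,t_0)$ and $\lambda=\nu((m_0,\infty))$. As $M\to\infty$, we have $m_0\to0$ and $\lambda\to\infty$.

\emph{Large sections.} For $m>m_0$, Lemma \ref{l:large} gives $|e|^{-2}\delta_ew_m(p)\le C_1m^{1/d}+\Psi/4$. Since $\int_{m_0}^\infty m^{1/d}\dd\nu=Cm_0^{1/d}\lambda$, for large $M$ we get
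\begin{equation}\label{e:gain}
\int_{m_0}^\infty\delta_e(w-w_m)(p)\dd\nu\ge\frac\lambda2\,\delta_ew(p).
\end{equation}

\emph{Small sections.} Let $|q-p|^2\le2\Lambda t_0$. Since $k>2$, we have $|q-p|\le CM^{-1/2}\eta(p)$. As $\zeta$ is locally Lipschitz, $|\eta(q)-\eta(p)|\le C|q-p|\le\eta(p)/2$. Maximality gives $\delta_ew(q)\le\delta_ew(p)(\eta(q)/\eta(p))^{-k}$, and so
\begin{equation}\label{e:touch}
\delta_ew(q)\le\delta_ew(p)\Big(1-k\,\frac{\zeta(q)-\zeta(p)}{\eta(p)}+C\,\frac{|q-p|^2}{\eta(p)^2}\Big).
\end{equation}
Let $m=V(p,t)$ with $t\le t_0$. We put $q=\grad u(y)$ in \eqref{e:touch} and average over $S(p,t)$. By Lemma \ref{l:small} and Jensen's inequality for $\varphi^*$, the mean of $\zeta(q)$ is at least $\zeta(p)-td$. Then \eqref{e:BM} gives
\[ \delta_ew_m(p)\le\delta_ew(p)\big(1+Ct\,\eta(p)^{-2}\big). \]
By \eqref{e:volume}, $t\le\min(t_0,Cm^{2/d})$. The $\nu$-integral of this minimum is $Ct_0^{1-s/2}$, and $t_0^{1-s/2}\eta(p)^{-2}=CM^{-2/k}$. Together with \eqref{e:dual} and \eqref{e:gain}, this yields
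\begin{equation}\label{e:lower}
\delta_eG(p)\ge\big(\lambda/2-CM^{-2/k}\big)\,\delta_ew(p).
\end{equation}

\emph{The equation.} Take $x_\pm\in\partial w(p\pm e)$ and $z\in\partial\varphi^*(p)$, and let $b=k\,\delta_ew(p)/\eta(p)>0$. Rearranging \eqref{e:touch}, for $q$ near $p$ we find
\[ (2+b)\big(w(q)-w(p)\big)\ge(x_++x_-+bz)\cdot(q-p)-O(|q-p|^2). \]
Since $w$ is convex, the point $x=(x_++x_-+bz)/(2+b)$ belongs to $\partial w(p)$. The convex function $H$ in \eqref{e:second} has its minimum at $z$. Therefore
\[ (2+b)H(x)\le H(x_+)+H(x_-)+bH(z)\le H(x_+)+H(x_-)+bH(x), \]
that is, $2H(x)\le H(x_+)+H(x_-)$. By convexity, and by maximality applied to $(p,2e)$,
\[ e\cdot(x_+-x_-)\le\delta_{2e}w(p)-\delta_ew(p)\le3\,\delta_ew(p). \]
So \eqref{e:second} gives $\delta_eG(p)\le2\,\delta_ew(p)$. This contradicts \eqref{e:lower} when $M$ is large.
\end{proof}

\section{H\"older continuity of the Hessian}\label{s:holder}

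We will see that the second derivatives of $u$ and of $w$ are both subsolutions of uniformly elliptic equations. Since $D^2w$ is the inverse of $D^2u$, this controls the Hessian from both sides. We fix $x_0$ and let $p_0=\grad u(x_0)$. All constants in this section are locally uniform in $x_0$.

\begin{lemma}[Two families of subsolutions]\label{l:subsolutions}
There are $r_0\in(0,1)$ and $C$ with the following property. For small $e\neq0$, let $v$ be either $|e|^{-2}\delta_eu(x_0+\cdot)$ or $|e|^{-2}\delta_ew(p_0+\cdot)$. Then $v$ is $C^{1,1}$ and $0\le v\le C$ in $B_{2r_0}$. For each $x\in B_{r_0}$ there is a kernel $k_x$, with $C^{-1}\le|z|^{d+s}k_x(z)\le C$, such that
\begin{equation}\label{e:sub}
\int_{B_{r_0}}\big(v(x+z)-v(x)-z\cdot\grad v(x)\big)k_x(z)\dd z\ge-C\big(1+|\grad v(x)|\big).
\end{equation}
\end{lemma}

\begin{proof}
The regularity and the bounds for $v$ follow from Propositions \ref{p:existence} and \ref{p:pogorelov}. We drop the translations from the notation. Let $x$ be near $x_0$ and $p=\grad u(x)$. We now know that $\tilde u_p(x+z)\approx\min(|z|^2,|z|)$. So the optimal kernel at $x$ satisfies
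\[ K_x(z)=\kappa\big(V(p,\tilde u_p(x+z))\big)\approx|z|^{-d-s}. \]

Let $v=|e|^{-2}\delta_eu$, which is bounded in $\R^d$. Using $K_x$ as a competitor at $x\pm e$,
\[ \int_{\R^d}\big(v(x+z)-v(x)-z\cdot\grad v(x)\big)K_x(z)\dd z\ge|e|^{-2}\delta_e(u-\varphi)(x)\ge-C. \]
Discarding the region $|z|>r_0$ gives \eqref{e:sub}.

Let $v=|e|^{-2}\delta_ew$. In \eqref{e:second} we have $e\cdot(x_+-x_-)\le C|e|^2$, and by convexity
\[ 2H(x)-H(x_+)-H(x_-)\le-\grad H(x)\cdot(x_++x_--2x)\le C|e|^2|\grad v(p)|. \]
Hence $|e|^{-2}\delta_eG(p)\le C(1+|\grad v(p)|)$. We split \eqref{e:dual} at $m_0=V(p,1)$. By Lemma \ref{l:large}, the range $m>m_0$ contributes at least $-C$ to $|e|^{-2}\delta_eG(p)$. For $m<m_0$ we use \eqref{e:BM}, and the fact that $\grad u-p$ has mean zero on each section. Fubini's theorem then gives
\[ \int\big(v(\grad u(y))-v(p)-(\grad u(y)-p)\cdot\grad v(p)\big)\big(K_x(y-x)-\kappa(m_0)\big)_+\dd y\ge-C\big(1+|\grad v(p)|\big). \]
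We make the bi-Lipschitz change of variables $p+z=\grad u(y)$. If $r_0$ is small, the new kernel is comparable to $|z|^{-d-s}$ in $B_{r_0}$. Outside $B_{r_0}$ it is bounded, and $p+z$ stays in a compact subset of $P$ on its support. This gives \eqref{e:sub}.
\end{proof}

\begin{lemma}[Weak Harnack inequality]\label{l:harnack}
Let $v$ be as in Lemma \ref{l:subsolutions} and $M(r)=\sup_{B_r}v$. For $r\le r_0/2$,
\begin{equation}\label{e:harnack}
\fint_{B_r}|v-M(r/4)|\le Cr^s\int_r^{2r_0}\frac{M(\rho)-M(r/4)}{\rho^{1+s}}\dd\rho+Cr^s .
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le\xi\le1$ be a standard bump function at scale $r$, equal to $1$ in $B_{r/4}$ and supported in $B_{r/2}$. Put $b=2(M(r)-M(r/4))+r^s$ and $\psi=v+b\xi$. The maximum of $\psi$ in $\overline B_r$ exceeds $M(r)$, so it is attained at some $x\in B_{r/2}$. There $\grad\psi(x)=0$ and $|\grad v(x)|\le Cb/r$. Since $s>1$ and $b\ge r^s$, \eqref{e:sub} gives
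\[ \int_{B_{r_0}}\big(\psi(x)-\psi(x+z)\big)k_x(z)\dd z\le Cb\,r^{-s}. \]
Let $y=x+z$. If $y\in B_r$, then $\psi(x)-\psi(y)\ge(M(r)-v(y)-b)_+$ and $k_x(z)\ge cr^{-d-s}$. If $y\notin B_r$, then $\psi(x)-\psi(y)\ge M(r)-M(|y|)$ and $k_x(z)\le C|y|^{-d-s}$. Thus
\[ \fint_{B_r}(M(r)-v)\le Cb+Cr^s\int_r^{2r_0}\frac{M(\rho)-M(r)}{\rho^{1+s}}\dd\rho . \]
Finally, $M(r)-M(r/4)$ is itself bounded by the right hand side of \eqref{e:harnack}, as we see from the range $r<\rho<2r$.
\end{proof}

\begin{prop}\label{p:c2alpha}
Near every point, $u$ is $C^{2,\alpha}$ for some $\alpha>0$.
\end{prop}

\begin{proof}
For a unit vector $\theta$, let $M_\theta(r)$ and $M^*_\theta(r)$ be the essential suprema of $u_{\theta\theta}$ in $B_r(x_0)$ and of $w_{\theta\theta}$ in $B_r(p_0)$. Take $e=h\theta$ in Lemma \ref{l:harnack} and let $h\to0$. The second difference quotients are averages of the second derivative along segments. So they converge in $L^1$, and their suprema converge for all but countably many radii. Hence \eqref{e:harnack} holds for $u_{\theta\theta}$ and $w_{\theta\theta}$, for all $r\le r_0/2$ by left continuity. Define the bounded nondecreasing function
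\[ \Sigma(r)=\int_{S^{d-1}}\big(M_\theta(r)-M_\theta(0+)+M^*_\theta(r)-M^*_\theta(0+)\big)\dd\theta, \]
and let
\[ E(r)=r^s\int_r^{2r_0}\frac{\Sigma(\rho)-\Sigma(r/4)}{\rho^{1+s}}\dd\rho+r^s . \]
We claim that
\begin{equation}\label{e:osc}
\operatorname*{ess\,osc}_{B_{cr}(x_0)}D^2u\le CE(r).
\end{equation}

Let $A$ and $A^*$ be the means of $D^2u$ in $B_r(x_0)$ and of $D^2w$ in $B_r(p_0)$. Integrating \eqref{e:harnack} in $\theta$, we see that each of the quantities
\begin{gather*}
\fint_{B_r(x_0)}|D^2u-A|,\qquad\int_{S^{d-1}}|M_\theta(r/4)-\theta\cdot A\theta|\dd\theta,\\
\fint_{B_r(p_0)}|D^2w-A^*|,\qquad\int_{S^{d-1}}|M^*_\theta(r/4)-\theta\cdot A^*\theta|\dd\theta
\end{gather*}
is at most $CE(r)$. Choose $c<1/4$ so that $\grad u(B_{cr}(x_0))\subset B_{r/4}(p_0)$. Averaging the identity $D^2w(\grad u)=(D^2u)^{-1}$ over $B_{cr}(x_0)$, we get $|A^*-A^{-1}|\le CE(r)$. So for almost every $x\in B_{cr}(x_0)$, the matrices $X=D^2u(x)-A$ and $Y=D^2u(x)^{-1}-A^{-1}$ satisfy
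\begin{equation}\label{e:XY}
\int_{S^{d-1}}\big((\theta\cdot X\theta)_++(\theta\cdot Y\theta)_+\big)\dd\theta\le CE(r).
\end{equation}
In the operator norm, $|Y|\le C|X|$. Either $|X|$ is an eigenvalue of $X$, or $\xi\cdot X\xi=-|X|$ for a unit vector $\xi$. In the second case, with $\xi'=A\xi$,
\[ \xi'\cdot(A+X)^{-1}\xi'\ge2\,\xi'\cdot\xi-\xi\cdot(A+X)\xi=\xi'\cdot A^{-1}\xi'+|X|, \]
so $Y$ has an eigenvalue which is at least $c|X|$. In both cases the left hand side of \eqref{e:XY} is at least $c|X|$. This proves \eqref{e:osc}.

The oscillation of $D^2u$ controls that of $D^2w$. So there is $c_1<1/4$ such that $\Sigma(c_1r)\le CE(r)$. In $E(r)$ we may replace $\Sigma(r/4)$ by the smaller number $\Sigma(c_1r)$, and move this term to the left. Since $\Sigma$ is bounded, we obtain
\[ \Sigma(c_1r)\le\vartheta\,s\,r^s\int_r^{2r_0}\frac{\Sigma(\rho)}{\rho^{1+s}}\dd\rho+Cr^s\qquad\text{for some }\vartheta<1 . \]
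Choose $\alpha\in(0,1)$ with $\vartheta s/(s-\alpha)<c_1^\alpha$. If $C_2$ is large and $\Sigma(\rho)\le C_2\rho^\alpha$ for all $\rho\ge r$, it follows that $\Sigma(c_1r)\le C_2(c_1r)^\alpha$. By induction, $\Sigma(r)\le C_2r^\alpha$ for all $r$. Then $E(r)\le Cr^\alpha$, and \eqref{e:osc} finishes the proof.
\end{proof}

\section{The tail of the operator}\label{s:tail}

Let $m_1>0$, and let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(0,m_1]$ and $\chi=0$ on $[2m_1,\infty)$. The contribution of the large sections to \eqref{e:dual} is a multiple of $w$ minus the function
\[ U(p)=\int_0^\infty(1-\chi(m))\,w_m(p)\dd\nu(m). \]
We study $U$ near a given slope. After translating and subtracting an affine function, we may assume that this slope is $0$ and that $u(0)=0$, $\grad u(0)=0$. This changes $U$ only by a translation and an affine function.

Let $D(p,t)=\{u(y)-p\cdot y<t\}$. Fix $t_1,q_0>0$ so that $\overline B_{q_0}\subset P$ and $|D(p,t_1)|<m_1$ for $|p|\le q_0$. We only consider such $p$, and $t\ge t_1$. In polar coordinates, the boundary of $D(p,t)$ consists of the points $y=R\theta$, where $R=R(p,t,\theta)$ solves $u(R\theta)-Rp\cdot\theta=t$. A prime on $R$, or on $J_k$ below, denotes a derivative in $t$. By \eqref{e:coercive} and convexity,
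\begin{equation}\label{e:R}
R\approx t,\qquad R'=\frac1{\theta\cdot(\grad u(y)-p)}\approx1,\qquad R''=-u_{\theta\theta}(y)\,(R')^3\le0 .
\end{equation}
We have $|R''|\le C$ because $D^2u$ is bounded. We also have $\int_{t_1}^\infty|R''|\dd t\le C$, because $R'$ is monotone and bounded. Put $\omega=-R^{d-1}R''\ge0$.

For $j\ge0$, let
\[ \chi_j(m)=\chi(2^{-(j+1)d}m)-\chi(2^{-jd}m),\qquad f_j=\chi_jF''\ge0,\qquad U_j=\int\chi_jw_m\dd\nu, \]
so that $U=\sum_jU_j$. For a unit vector $e$, define
\begin{equation}\label{e:W}
W_j(p)=\frac12\int f_j(|D(p,t)|)\iint\big(e\cdot(y-\bar y)\big)^4\,\omega\,\bar\omega\dd\theta\dd\bar\theta\dd t\ \ge0,
\end{equation}
where $\bar y$ and $\bar\omega$ are the values of $y$ and $\omega$ at $\bar\theta$.

\begin{lemma}\label{l:dyadic}
The function $U_j$ is $C^4$ in $B_{q_0}$, and there
\[ \|U_j\|_{C^3}\le C2^{j(1-s)},\qquad|\partial_e^4U_j+W_j|\le C2^{j(1-s)},\qquad W_j\le C2^{j(2-s)}. \]
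\end{lemma}

\begin{proof}
We compute as if $u$ were smooth. The final formulas involve only two derivatives of $u$ on a compact set, so they extend to $u\in C^2$ by mollification. Let $\varrho=2^j$ and
\[ J_k(p,t)=\int_{D(p,t)}(e\cdot y)^k\dd y=\frac1{d+k}\int(e\cdot\theta)^kR^{d+k}\dd\theta . \]
The derivative of $R$ with respect to $p$, in the direction $e$, is $(e\cdot\theta)RR'$. Hence $\partial_eJ_k=J_{k+1}'$. On the support of $f_j(J_0)$ we have $t\approx\varrho$. In that range, \eqref{e:R} gives
\begin{equation}\label{e:J}
\begin{gathered}
|J_k'|+|J_k''|+\int_{t\approx\varrho}|J_k''|\dd t\le C\varrho^{d+k-1},\\
J_k''=-\int(e\cdot y)^k\omega\dd\theta+O(\varrho^{d+k-2}).
\end{gathered}
\end{equation}
Also, the $i$-th derivative of $f_j$ is $O(\varrho^{-s-(2+i)d})$.

The gradient of $w_m$ is the barycenter of the optimal set. So $m\,\partial_ew_m=J_1$, evaluated at the height where $J_0=m$. The derivative of this height in the direction $e$ is $-J_1'/J_0'$. Therefore
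\begin{equation}\label{e:dupin}
m\,\partial_e^2w_m=\Gamma/J_0',\qquad\text{where }\Gamma=J_0'J_2'-(J_1')^2 .
\end{equation}
We integrate against $\chi_j\dd\nu$, change variables by $m=J_0(p,t)$, and differentiate once more:
\begin{align*}
\partial_e^2U_j&=\int f_j(J_0)\,\Gamma\dd t,\\
\partial_e^3U_j&=\int\Big(f_j'(J_0)J_1'\,\Gamma+f_j(J_0)\big(J_1''J_2'+J_0'J_3''-2J_1'J_2''\big)\Big)\dd t .
\end{align*}
By \eqref{e:J}, both are $O(\varrho^{1-s})$. So are $U_j$ and $\grad U_j$, since $|w_m|+|\grad w_m|\le C\varrho$ on the support of $\chi_j$. Mixed derivatives are bounded by polarization.

The derivative in the direction $e$ of the last inner bracket is
\[ J_2'J_2'''+J_0'J_4'''-2J_1'J_3'''+2J_1''J_3''-2(J_2'')^2 . \]
We integrate the first three terms by parts in $t$, and get
\[ \partial_e^4U_j=-\int f_j(J_0)\big(J_0''J_4''-4J_1''J_3''+3(J_2'')^2\big)\dd t+\mathcal R . \]
Here $\mathcal R$ is a sum of integrals of terms of the form $f_j''(J_0)J'J'J'J'$ and $f_j'(J_0)J'J'J''$, in which the omitted indices add up to $4$. By \eqref{e:J}, $\mathcal R=O(\varrho^{1-s})$, and the main term is $O(\varrho^{2-s})$. In the main term we may replace each $J_k''$ by $-\int(e\cdot y)^k\omega\dd\theta$, with an error $O(\varrho^{1-s})$. By the binomial formula, the result is exactly $-W_j$.
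\end{proof}

\begin{prop}\label{p:tail}
For every $m_1>0$, the function $U$ is locally $C^{2+s}$ in $P$.
\end{prop}

\begin{proof}
By Lemma \ref{l:dyadic}, the series $\sum U_j$ converges in $C^3(B_{q_0})$, and
\[ |D^3U(p)-D^3U(q)|\le C\sum_{j\ge0}\min\big(2^{j(1-s)},\,2^{j(2-s)}|p-q|\big)\le C|p-q|^{s-1}. \qedhere \]
\end{proof}

\section{The optimal exponent}\label{s:optimal}

We keep the normalization of section \ref{s:tail} and work near the origin. The contribution of the small sections to the operator is
\[ N[v](x)=\int_0^\infty\chi(m)\min_{|A|=m}\fint_A\big(v(x+z)-v(x)-z\cdot\grad v(x)\big)\dd z\dd\nu(m). \]
With $\lambda=\int(1-\chi)\dd\nu$, the equation and \eqref{e:dual} give
\begin{equation}\label{e:split}
N[u]=u-\varphi-\lambda\,(x\cdot\grad u-u)+U(\grad u).
\end{equation}
For a coefficient $a(x,z)$, we write
\[ L_av(x)=\int_{\R^d}\big(v(x+z)-v(x)-z\cdot\grad v(x)\big)\frac{a(x,z)}{|z|^{d+s}}\dd z . \]

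\subsection{Higher regularity}

\begin{lemma}[Linearization]\label{l:linear}
Suppose that $u\in C^{\beta+2}$ near $0$, where $\beta>0$ is not an integer. Let $r$ be small, and let $m_1$ be small depending on $r$. For a unit vector $e$ and small $h$, the quotient $u^h=(u(\cdot+he)-u)/h$ satisfies
\[ L_au^h=\frac{N[u](\cdot+he)-N[u]}h\qquad\text{in }B_r . \]
Here $a\ge0$, $a=0$ for $|z|\ge r$, $a\ge c$ for $|z|\le r'$, and $\|a(\cdot,z)\|_{C^\beta(B_r)}\le C$. The positive constants $c,r',C$ do not depend on $h$.
\end{lemma}

\begin{proof}
For $\sigma\in[0,1]$, the functions $v_\sigma=u+\sigma hu^h$ are convex. In a fixed neighborhood of $0$ they are bounded in $C^{\beta+2}$ and satisfy $D^2v_\sigma\ge cI$. Let $V_\sigma(x,z)$ be the volume of the section of $v_\sigma$ at $x$ whose boundary contains $x+z$. Put
\[ \kappa_0(m)=\int_m^\infty\chi F'',\qquad a_\sigma(x,z)=|z|^{d+s}\kappa_0(V_\sigma(x,z)). \]
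The function $\sigma\mapsto N[v_\sigma](x)$ is a minimum of affine functions. Freezing the optimal sets, we see that $hL_{a_\sigma}u^h(x)$ is a supergradient at $\sigma$. Integrating in $\sigma$ gives the equation, with $a=\int_0^1a_\sigma\dd\sigma$.

For $|z|\le r$ we have $V_\sigma\approx|z|^d$, and for $|z|\ge r$ we have $V_\sigma\ge cr^d\ge2m_1$. This gives the statements about the support and the lower bound.

Fix $z$ with $\ell=|z|\le r$. The rescaled function
\begin{align*}
g(x,\xi)&=\ell^{-2}\big(v_\sigma(x+\ell\xi)-v_\sigma(x)-\ell\xi\cdot\grad v_\sigma(x)\big)\\
&=\int_0^1(1-\tau)\,\xi\cdot D^2v_\sigma(x+\tau\ell\xi)\,\xi\dd\tau
\end{align*}
is bounded in $C^\beta$ jointly in $x\in B_r$ and $|\xi|\le C$, uniformly in $\ell$. It is convex in $\xi$ and comparable to $|\xi|^2$, so its radial derivative is bounded below where $|\xi|\approx1$. Let $\rho(x,\theta)\approx1$ solve $g(x,\rho\theta)=g(x,z/\ell)$. Then $\rho$ is bounded in $C^\beta$ as a function of $x$. For $\beta<1$ this follows directly from the lower bound on the radial derivative, and for $\beta>1$ from the implicit function theorem. The same bound holds for $\ell^{-d}V_\sigma=\frac1d\int\rho^d\dd\theta$. Finally, the functions $m\mapsto\ell^{d+s}\kappa_0(\ell^dm)$ are smooth for $m\approx1$, uniformly in $\ell\le r$.
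\end{proof}

We use the following Schauder estimate of Dong and Kim \cite[Theorem 1.8]{DK}, which requires no symmetry and no regularity in $z$. Let $\alpha\in(0,1)$, let $a$ lie between two positive constants, and let $a(\cdot,z)$ be bounded in $C^\alpha(\R^d)$ uniformly in $z$. Then
\begin{equation}\label{e:DK}
\|v\|_{C_*^{\alpha+s}(\R^d)}\le C\|L_av-v\|_{C^\alpha(\R^d)}\qquad\text{for all }v\in C_*^{\alpha+s}(\R^d).
\end{equation}

\begin{lemma}[A gain of $s-1$ derivatives]\label{l:step}
Let $\beta\in(0,1+s]$ be a noninteger. If $u\in C^{\beta+2}$ and $\varphi\in C^{\beta+1}$ near $0$, then $u\in C_*^{\beta+1+s}$ near $0$.
\end{lemma}

\begin{proof}
Let $a$ be as in Lemma \ref{l:linear}. We first show that for $v\in C^{\beta+2}(B_{2r})$,
\begin{equation}\label{e:local}
\|v\|_{C_*^{\beta+s}(B_{r/4})}\le C\big(\|L_av\|_{C^\beta(B_r)}+\|v\|_{C^{\beta+1}(B_{2r})}\big).
\end{equation}
Take cutoff functions $\xi\in C_c^\infty(B_{r/2})$ and $\bar\xi\in C_c^\infty(B_r)$, with $\xi=1$ in $B_{r/4}$ and $\bar\xi=1$ in $B_{3r/4}$. The coefficient
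\[ \bar a(x,z)=\bar\xi(x)\big(a(x,z)+1_{\{|z|>r'\}}\big)+1-\bar\xi(x) \]
lies between two positive constants and is $C^\beta$ in $x$. The difference $L_{\bar a}(\xi v)-\xi L_av$ consists of
\[ \bar\xi\,vL_a\xi+\bar\xi\int\big(v(x+z)-v(x)\big)\big(\xi(x+z)-\xi(x)\big)\frac{a(x,z)}{|z|^{d+s}}\dd z \]
and of integrals over $|z|>\min(r',r/4)$. So its norm in $C^\beta(\R^d)$ is at most $C\|v\|_{C^{\beta+1}(B_{2r})}$.

Write $\beta=n+\alpha$ with $\alpha\in(0,1)$, and differentiate $L_{\bar a}(\xi v)$ $n$ times. When a derivative falls on $\bar a$, at most $n-1$ derivatives fall on $\xi v$. Such terms are bounded in $C^\alpha$ by $C\|v\|_{C^{\beta+1}(B_{2r})}$. Applying \eqref{e:DK} to the $n$-th derivatives of $\xi v$, we get \eqref{e:local}.

By Proposition \ref{p:tail}, the right hand side of \eqref{e:split} is $C^{\beta+1}$ near $0$. So $L_au^h$ is bounded in $C^\beta(B_r)$ and $u^h$ is bounded in $C^{\beta+1}(B_{2r})$, uniformly in $h$. We apply \eqref{e:local} to $u^h$ and let $h\to0$.
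\end{proof}

We now have all the pieces of the regularity theorem.

\begin{thm}\label{t:main}
Let $d\ge1$ and $s\in(1,2)$, and let $\varphi$ satisfy \eqref{e:H}. Then \eqref{e:problem} has a unique solution $u$. It is of class $C^3$, and $u>\varphi$ and $D^2u>0$ everywhere.

If $\varphi$ is locally $C^\gamma$ in an open set, for a noninteger $\gamma\in(1,2+s]$, then $u$ is locally $C_*^{\gamma+s}$ in that set. In particular, if $\varphi$ is smooth, then $u$ is locally $C_*^{2+2s}$ in $\R^d$.
\end{thm}

\begin{proof}
By Proposition \ref{p:c2alpha}, near any point we have $u\in C^{\beta+2}$ for some noninteger $\beta\in(0,\gamma-1]$. Lemma \ref{l:step} allows us to replace $\beta$ by any noninteger up to $\min(\beta+s-1,\gamma-1)$. After finitely many steps we reach $\beta=\gamma-1$, and one more step gives $u\in C_*^{\gamma+s}$. By \eqref{e:H}, every $\gamma\in(1,2)$ is always allowed, so $u\in C^3$. The other statements are in Proposition \ref{p:existence}, Lemma \ref{l:flat} and Proposition \ref{p:pogorelov}.
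\end{proof}

\subsection{A smooth datum with a nonsmooth solution}

The term $W_j$ in Lemma \ref{l:dyadic} has a sign, and it is large when the radial slope of $u$ jumps at distance $2^j$. We use a datum with a sequence of such jumps, rounded at scale one. Let $g$ be a smooth convex function with $g(t)=\max(t,0)$ for $|t|\ge1$, and let
\begin{equation}\label{e:example}
\varphi(x)=\sqrt{1+|x|^2}+\sum_{k\ge1}2^{-k}g(|x|-r_k),\qquad r_k=2^{k^2}.
\end{equation}
This function is smooth, $D^2\varphi>0$, its derivatives of every positive order are bounded, and $\varphi(Rx)/R\to2|x|$. By uniqueness, the solution is radial. We subtract $u(0)$ from $u$ and $\varphi$, and write $u(x)=\psi(|x|)$.

\begin{lemma}\label{l:rough}
For the datum \eqref{e:example}, and any $m_1>0$ and $\eps>0$, the function $U$ is not $C^{2+s+\eps}$ in any neighborhood of $0$.
\end{lemma}

\begin{proof}
We first check that $u$ inherits the jumps of $\varphi$. Let $\ell_k=A2^k$ and $I_k=[r_k-\ell_k,r_k+\ell_k]$, where $A$ is a large constant and $k$ is large. The second difference of the profile of $\varphi$ at $r_k$, with step $\ell_k$, is at least $A-g(0)$. Since $u-\varphi$ is bounded, we can fix $A$ so that $\delta_{\ell_k}\psi(r_k)\ge A/2$. As $\delta_{\ell_k}\psi(r_k)\le\ell_k\int_{I_k}\psi''$,
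\begin{equation}\label{e:jump}
\int_{I_k}\psi''\ge2^{-k-1}.
\end{equation}

Fix a unit vector $e$, and let $W=\sum_jW_j$. By Lemma \ref{l:dyadic}, for $0<\bar q<q_0$,
\begin{equation}\label{e:third}
\partial_e^3U(-\bar qe)-\partial_e^3U(\bar qe)\ge\int_{-\bar q}^{\bar q}W(qe)\dd q-C\bar q .
\end{equation}
The integrand in \eqref{e:W} is nonnegative, so we may restrict it to $e\cdot\theta\ge1/2$ and $e\cdot\bar\theta\le-1/2$. Fix such $\theta$ and $\bar\theta$. Given $\rho,\bar\rho\in I_k$, define
\[ q=\frac{\psi(\rho)-\psi(\bar\rho)}{\rho\,e\cdot\theta-\bar\rho\,e\cdot\bar\theta},\qquad t=\psi(\rho)-q\rho\,e\cdot\theta . \]
Then $|q|\le q_k:=C2^k/r_k$ and $t\approx r_k$. Moreover $R(qe,t,\theta)=\rho$ and $R(qe,t,\bar\theta)=\bar\rho$. Thus $(\rho,\bar\rho)\mapsto(q,t)$ is injective, and by \eqref{e:R},
\[ \Big|\det\frac{\partial(\rho,\bar\rho)}{\partial(q,t)}\Big|=R'\bar R'\,\big(\rho\,e\cdot\theta-\bar\rho\,e\cdot\bar\theta\big)\approx r_k . \]
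At these points we have
\[ \sum_jf_j(|D|)=F''(|D|)\approx r_k^{-s-2d},\qquad e\cdot(y-\bar y)\approx r_k,\qquad\omega\bar\omega\approx r_k^{2d-2}\psi''(\rho)\psi''(\bar\rho). \]
Changing variables and using \eqref{e:jump},
\[ \int_{-q_k}^{q_k}W(qe)\dd q\ge c\,r_k^{-s-2d}\,r_k^4\,r_k^{2d-2}\,r_k^{-1}\Big(\int_{I_k}\psi''\Big)^2\ge c\,4^{-k}r_k^{1-s}. \]

Suppose that $U\in C^{2+s+\eps}$ near $0$, where we may assume $\eps<2-s$. Then \eqref{e:third} gives
\[ 4^{-k}r_k^{1-s}\le Cq_k^{s-1+\eps}\le C2^kr_k^{1-s-\eps}. \]
This says that $2^{\eps k^2}\le C8^k$, which is false for large $k$.
\end{proof}

Reading \eqref{e:split} backwards, we transfer this failure from $U$ to $u$.

\begin{thm}\label{t:example}
Let $d\ge1$ and $s\in(1,2)$, and let $\varphi$ be the smooth, strictly convex function \eqref{e:example}. For every $\eps>0$, the solution of \eqref{e:problem} fails to be $C^{2+2s+\eps}$ in every neighborhood of the origin.
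\end{thm}

\begin{proof}
Suppose that $u\in C^{2+2s+2\eps}$ near $0$. We may assume that $2\eps<\min(s-1,2-s)$ and that this exponent is not an integer. Let $\beta=1+s+\eps$. Since $\beta+2<2+2s$, Lemma \ref{l:linear} applies. The quotients $u^h$ are bounded in $C^{\beta+s+\eps}(B_{3r})$, so for $|z|\le r$,
\[ \|u^h(\cdot+z)-u^h-z\cdot\grad u^h\|_{C^\beta(B_r)}\le C|z|^{s+\eps}. \]
Hence $L_au^h$ is bounded in $C^\beta(B_r)$ uniformly in $h$, and $N[u]\in C^{\beta+1}$ near $0$. By \eqref{e:split}, $U(\grad u)\in C^{\beta+1}$. Since $D^2u(0)>0$, the map $\grad u$ is a local diffeomorphism of class $C^{\beta+1}$. Therefore $U\in C^{2+s+\eps}$ near $0$, which contradicts Lemma \ref{l:rough}.
\end{proof}

\section{Some remarks and open questions}\label{s:questions}

\subsection{The assumptions on the datum}

The last condition in \eqref{e:H} cannot be removed. If the graph of $\varphi$ contains a line, then all its sections are unbounded and $\MA\varphi=0$. The solution is then $u=\varphi$. Its Hessian is degenerate and need not be continuous.

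\subsection{Data which approach their cone quickly}

The datum \eqref{e:example} satisfies the hypotheses stated in \cite{CS}, but it approaches its cone slowly. It does not have the decay $|(-\Delta)^{s/2}\varphi|\le C|x|^{1-s}$ which is used there to build a barrier. This is one reason for including Proposition \ref{p:existence}. Theorem \ref{t:main} also covers data with faster convergence, but we do not claim that its exponent is optimal in such smaller classes. The proof of Lemma \ref{l:step} shows that $U$ is the only obstruction to smoothness. Improving Proposition \ref{p:tail} would require decay estimates for the derivatives of $u$ at infinity, which we have not proved.

\medskip
\noindent\textbf{Question.} Suppose that $\varphi$ satisfies \eqref{e:H} and $|D^k\varphi(x)|\le C_k(1+|x|)^{1-k}$ for all $k\ge1$. Is $u$ of class $C^\infty$?

\subsection{Interior regularity}

Proposition \ref{p:pogorelov} uses the structure of the right hand side $u-\varphi$ in the whole space. So our results do not settle the question in \cite{CS} about solutions of $\MA u=1$ in a ball. Our constants also degenerate as $s\to2$.

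\medskip
\noindent\textbf{Question.} Is there a local $C^{2,\alpha}$ estimate for \eqref{e:problem}, with the operator multiplied by $2-s$, which is uniform as $s\to2$?

\end{document}
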